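\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\K{\mathcal{K}}
\def\p{\partial}
\def\e{\varepsilon}
\def\O{\Omega}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dive}{div}

\title[On the openness of mappings of finite distortion]{On the openness of mappings of finite distortion in the critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u\in W^{1,n}(\O,\R^n)$, $n\geq 3$, be a non-constant mapping of finite distortion. Iwaniec and \v{S}ver\'ak conjectured that $u$ is open and discrete as soon as its outer distortion $K_O$ belongs to $L^{n-1}$. Discreteness was disproved by Hencl and Rajala. We show that openness fails too, even for Lipschitz maps with positive Jacobian. The counterexample is assembled from pieces that reduce, in cylindrical coordinates, to planar maps with positive determinant. More generally, for all $p,q\geq 1$ with $1/p+1/q\geq n/(n-1)$ we obtain a map which is neither open nor discrete, with inner distortion in $L^p$ and outer distortion in $L^q$. We then prove that for all the other pairs $p,q\geq 1$ such maps are open and discrete.
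\end{abstract}

\maketitle

\section{Introduction}

A deformation of an elastic body is expected to send interior points to interior points, and not to crush a curve to a point. Since the work of Ball \cite{Ball}, these properties have been deduced from integral bounds on the ratios between the minors of the deformation gradient. The natural framework is the following (see \cite{HK,IM}).

\begin{definition}
Let $\O\subset\R^n$ be a domain. A map $u\in W^{1,n}_{\rm loc}(\O,\R^n)$ has \emph{finite distortion} if $\det Du\geq0$ a.e.\ and $Du=0$ a.e.\ on $\{\det Du=0\}$. Its \emph{outer} and \emph{inner distortions} are
\[
K_O=\frac{|Du|^n}{\det Du},\qquad K_I=\frac{|\cof Du|^n}{(\det Du)^{n-1}}
\]
where $\det Du>0$, and $K_O=K_I=1$ elsewhere.
\end{definition}

Such a map has a continuous representative \cite{VG}, which we always use. It is \emph{open} if it sends open sets to open sets, and \emph{discrete} if no fibre $u^{-1}(y)$ has an accumulation point in $\O$.

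Reshetnyak \cite{Re} proved that a non-constant map with bounded distortion is open and discrete. In the plane, Iwaniec--\v{S}ver\'ak \cite{IS} showed that $K_O\in L^1_{\rm loc}$ is enough, and they conjectured that in dimension $n$ the right assumption is
\begin{equation}\label{IS}
K_O\in L^{n-1}_{\rm loc}(\O).
\end{equation}
An example of Ball \cite{Ball} rules out every smaller exponent, and Manfredi--Villamor \cite{MV} proved openness and discreteness for every larger one. Under \eqref{IS} the conclusion is known with additional hypotheses. It holds if the components of the fibres are compact (Hencl--Mal\'y \cite{HM}), and for such maps $K_I\in L^1_{\rm loc}$ is already sufficient (Rajala \cite{Ra2}). It also holds if $K_I\in L^p_{\rm loc}$ for some $p>1$ (Rajala \cite{Ra1}). An open mapping theorem under \eqref{IS} and the Ciarlet--Ne\v{c}as condition is used in magnetoelasticity in the recent work \cite{DS}.

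Without additional hypotheses, Hencl--Rajala \cite{HR} disproved one half of the conjecture: a Lipschitz map satisfying \eqref{IS} can send a segment to a point. To our knowledge the other half has remained undecided.\\

\textbf{Problem 1}: Let $n\geq3$. Is every non-constant mapping of finite distortion which satisfies \eqref{IS} open?\\

The results of Rajala show that the inner distortion matters as well, which leads to a more general question.\\

\textbf{Problem 2}: For which $p,q$ do the conditions $K_I\in L^p_{\rm loc}$ and $K_O\in L^q_{\rm loc}$ imply openness? For which do they imply discreteness?\\

We solve both problems. The main result is a counterexample.

\begin{theorem}\label{main}
Let $n\geq3$ and let $p,q\geq1$ satisfy
\[
\frac1p+\frac1q\geq\frac{n}{n-1}.
\]
There exist a bounded open cylinder $\O\subset\R^n$ and a Lipschitz map $u:\O\to\R^n$ with
\[
\det Du>0\ \text{ a.e.},\qquad K_I\in L^p(\O),\qquad K_O\in L^q(\O),
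\]
such that $u=0$ on the axis of $\O$ and $u$ omits a sequence of points converging to $0$. In particular $u$ is neither open nor discrete.
\end{theorem}

The pair $(p,q)=(1,n-1)$ answers Problem 1 in the negative. The pair $(n-1,1)$ shows that $K_I\in L^{n-1}$ gives neither openness nor discreteness.

The proof uses a reduction similar to the one on which Henao--Rodiac \cite{HeRo} base their existence theorem for axisymmetric neo-Hookean bodies, another problem with critical exponent $n-1$. In cylindrical coordinates the deformation is governed by a planar map $v$ of the meridian half-plane, its Jacobian has the sign of $\det Dv$, and the degeneracy allowed by the critical exponent is confined to the axis. They use this to obtain compactness away from the axis. We use our reduction to construct maps, with the rotations of the target replaced by a branched covering $Z:\Sp^{n-2}\times\R\to\Sp^{n-1}$ of Zorich type \cite{Zo}. Each distortion estimate then becomes a computation with a $2\times2$ matrix.

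For Problem 1 we begin with
\[
u_0(r,\theta,z)=r^zZ(\theta,\log r),
\]
a variant of the example in \cite{HR}. This map collapses the axis, but it is open. Two facts allow us to destroy openness. First, a thin tube around the axis can be refilled, at small cost, by a map that does not vanish. Second, since $Z$ is branched, there are topological balls close to $0$ whose \emph{whole} preimage is a single tube running beside the axis. Refilling that tube removes a point from the image. For the other exponents we must also let the number of sheets of $Z$ around the axis vary from point to point.

The topological ingredients have classical sources. The second fact is the description of a solid torus as a double branched cover of a ball, as in Montesinos \cite{Mo}. The variable number of sheets is obtained from maps of Latt\`es type \cite{Ma}, and is an elementary relative of Rickman's deformation of branched coverings \cite{Ri1}.

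The second result says that Theorem \ref{main} covers all the exponents for which something can go wrong.

\begin{theorem}\label{positive}
Let $n\geq3$ and let $1\leq p,q<\infty$ satisfy
\[
\frac1p+\frac1q<\frac{n}{n-1}.
\]
Then every non-constant mapping of finite distortion $u\in W^{1,n}_{\rm loc}(\O,\R^n)$ with $K_I\in L^p_{\rm loc}(\O)$ and $K_O\in L^q_{\rm loc}(\O)$ is open and discrete.
\end{theorem}

The cases $q>n-1$ and $q=n-1$ are the theorems of \cite{MV} and \cite{Ra1}. Since $K_O\leq K_I^{n-1}$, the single assumption $K_I\in L^p_{\rm loc}$ is sufficient exactly when $p>n-1$. For this single assumption we refer also to \cite{HR}, and we claim no priority for its sufficiency when $p>n-1$ or for the failure of discreteness when $p<n-1$. What we believe to be new is the failure of openness, the treatment of the whole critical line, and the resulting exact condition on $(p,q)$. The proof of Theorem \ref{positive} uses the Sobolev inequality on spheres together with adapted radial cut-off functions. We take this device from the work of Bella--Sch\"affner \cite{BS} on non-uniformly elliptic equations, where a condition of the same form appears.

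Section 2 fixes the notation and states the reduction to the meridian half-plane. Theorem \ref{main} is proved in Section 3 and Theorem \ref{positive} in Section 4. The branched coverings are constructed in the Appendix.

\section{Notations and Definitions}

Throughout, $n\geq3$. We write $B^k$ for the open unit ball of $\R^k$ and $\Sp^{k-1}$ for its boundary. The norm of a matrix is the operator norm, and $A^T\cof A=(\det A)I$. If $\lambda_1\geq\dots\geq\lambda_n>0$ are the singular values of $Du$, then
\begin{equation}\label{sv}
K_O=\frac{\lambda_1^n}{\lambda_1\cdots\lambda_n},\qquad K_I=\frac{\lambda_1\cdots\lambda_n}{\lambda_n^n}.
\end{equation}
In particular $K_O\leq K_I^{n-1}$ and $K_I\leq K_O^{n-1}$.

We denote by $|du|^2$ the quadratic form $\xi\mapsto|Du\,\xi|^2$. For functions or quadratic forms, $a\approx b$ means $C^{-1}b\leq a\leq Cb$ almost everywhere. By the area formula, a locally Lipschitz map whose Jacobian is non-zero a.e.\ pulls null sets back to null sets. Hence the chain rule holds a.e.\ when such a map is followed by a Lipschitz map.

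Points of $\R^n$ are written $x=(x',z)\in\R^{n-1}\times\R$, and we set
\[
r=|x'|,\qquad\theta=x'/r\in\Sp^{n-2},\qquad\tau=\log(1/r).
\]
The round metric of $\Sp^{n-2}$ is denoted by $d\theta^2$. The next two lemmas are proved in the Appendix. Their constants depend only on $n$.

\begin{lemma}\label{reduction}
There exist $\e_0>0$, an orientation of the target $\R^n$, and a locally Lipschitz map
\[
[0,\infty)\times\Sp^{n-2}\times\R\to\Sp^{n-1},\qquad(\mu,\theta,\zeta)\mapsto Z_\mu(\theta,\zeta),
\]
such that $Z:=Z_0$ is $2$-periodic in $\zeta$ and the following holds. Let $v=(\sigma,\zeta)$ and $\mu\geq0$ be smooth functions of $(\tau,z)$, and let $m=2^\mu$. Assume that
\begin{equation}\label{hyp}
\det Dv=\p_\tau\sigma\,\p_z\zeta-\p_z\sigma\,\p_\tau\zeta>0,\qquad d\mu^2\leq\e_0^2\big(d\sigma^2+m^{4-2n}d\zeta^2\big).
\end{equation}
Then the map
\begin{equation}\label{ansatz}
u=e^{-\sigma}Z_\mu(\theta,\zeta)
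\end{equation}
has positive Jacobian a.e.\ and
\begin{equation}\label{form}
|du|^2\approx e^{-2\sigma}\big(d\sigma^2+m^{4-2n}d\zeta^2+m^2d\theta^2\big).
\end{equation}
\end{lemma}

We use this orientation of the target in Section 3. This amounts, at most, to composing the final map with a reflection. For $w\in\R^{n-1}\setminus\{0\}$ we let
\[
G(w,\zeta)=|w|\,Z(w/|w|,\zeta).
\]
We also fix $w_*=(\frac12,0,\dots,0)\in\R^{n-1}$ and the open ball $D_*=B(w_*,\frac18)$.

\begin{lemma}\label{blocks}
\begin{itemize}
\item[i)] There is a Lipschitz map $Y:\overline{B^{n-1}}\to\Sp^{n-1}$ such that $Y(\theta)=Z(\theta,0)$ on $\Sp^{n-2}$, $|dY|^2\approx|dw|^2$, and $(w,z)\mapsto e^{-z}Y(w)$ has positive Jacobian a.e.
\item[ii)] There is an injective, orientation preserving Lipschitz map $\Phi:\overline{B^n}\to\{\frac38\leq|y|\leq\frac58\}$ such that $|d\Phi|^2\approx|dy|^2$ and
\begin{align}
\Phi(Z(\theta,\zeta))&=G(w_*+\theta/8,\zeta)&&\text{for all }\theta,\zeta,\label{Phi1}\\
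G(w,\zeta)&\neq\Phi(0)&&\text{for all }w\notin D_*\cup\{0\}\text{ and all }\zeta.\label{Phi2}
\end{align}
\end{itemize}
\end{lemma}

In Section 4 we need three standard properties of a continuous map $u\in W^{1,n}_{\rm loc}(\O,\R^n)$ with $\det Du\geq0$ (see \cite{HK,IM}).
\begin{itemize}
\item[*] For $g\in C^1(\R^n,\R^n)$ and $\varphi$ Lipschitz with compact support in $\O$,
\begin{equation}\label{div}
\int_\O\varphi\,(\dive g)(u)\det Du=-\int_\O g(u)\cdot(\cof Du)\nabla\varphi.
\end{equation}
\item[*] There is a Borel set $\O_+$, of full measure in $\{\det Du>0\}$, such that for all Borel $\varphi\geq0$
\begin{equation}\label{area}
\int_\O\varphi\det Du\,dx=\int_{\R^n}\sum_{x\in\O_+\cap u^{-1}(y)}\varphi(x)\,dy.
\end{equation}
\item[*] If $U\Subset\O$ is open and $\phi\in C_c(\R^n\setminus u(\p U))$, then
\begin{equation}\label{deg}
\int_U\phi(u)\det Du\,dx=\int_{\R^n}\phi(y)\deg(u,U,y)\,dy.
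\end{equation}
\end{itemize}

\section{Proof of Theorem \ref{main}}

Since $p\geq1$ we have $1\leq q\leq n-1$. Increasing $p$, we may assume that $1/p+1/q=n/(n-1)$. There is then $\alpha\in[0,1]$ such that
\begin{equation}\label{alpha}
\frac{n-1}{q}=1+(n-2)\alpha,\qquad\frac{n-1}{p}=n-1-(n-2)\alpha.
\end{equation}
Problem 1 corresponds to $\alpha=0$, and in that case $\mu$ will vanish identically. In this section the constants depend only on $n$ and $\alpha$. We work in the cylinder
\[
\O=\{r<r_0,\ z\in I\},\qquad I=\begin{cases}(2,3)&\text{if }\alpha=0,\\(0,\alpha/n^2)&\text{if }\alpha>0,\end{cases}
\]
where $r_0\leq e^{-2}$ is small. We let $\K(u)=K_I^p+K_O^q$ and
\[
H=H(r)=\frac1{r\tau}=\frac{e^\tau}{\tau}.
\]
The function $H\geq1$ increases as $r$ decreases. Because $n\geq3$,
\begin{equation}\label{Hint}
\int_\O H^{n-1}dx=C\int_{\log(1/r_0)}^\infty\frac{d\tau}{\tau^{n-1}}<\infty.
\end{equation}
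The quadratic form we aim for is
\[
\mathfrak g=H^{2\alpha}(d\tau^2+\tau^2dz^2)+d\theta^2=r^{-2}\big(H^{2\alpha}dr^2+r^2d\theta^2+H^{2\alpha-2}dz^2\big).
\]
If $|du|^2\approx\lambda^2\mathfrak g$ for some function $\lambda>0$, the singular values of $Du$ are comparable to $\lambda/r$ times $H^\alpha,1,\dots,1,H^{\alpha-1}$. Hence \eqref{sv} and \eqref{alpha} give
\begin{equation}\label{good}
|du|^2\approx\lambda^2\mathfrak g\quad\Longrightarrow\quad\K(u)\leq CH^{n-1}\ \text{ and }\ |Du|\leq C\lambda H^\alpha/r.
\end{equation}

The construction takes three propositions. The first one collapses the axis. Let $u_0$ be given by \eqref{ansatz} with
\begin{equation}\label{base}
\begin{array}{llll}
m=1,&\sigma=\tau z,&\zeta=-\tau&\text{if }\alpha=0,\\[2pt]
m=e^{\tau z},&\sigma=H^\alpha m,&\zeta=H^\alpha m^{n-1}&\text{if }\alpha>0,
\end{array}
\end{equation}
and let $u_0=0$ on the axis.

\begin{proposition}\label{collapse}
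If $r_0$ is small, then $u_0$ is Lipschitz in $\O$, $\det Du_0>0$ and $\K(u_0)\leq CH^{n-1}$ a.e., and $\|Du_0\|_{L^\infty(\{r<\delta\})}\to0$ as $\delta\to0$.
\end{proposition}

\begin{proof}
If $\alpha=0$, then $\det Dv=\tau>0$ and
\[
d\sigma^2+d\zeta^2=(z\,d\tau+\tau\,dz)^2+d\tau^2\approx d\tau^2+\tau^2dz^2.
\]
Lemma \ref{reduction} gives $|du_0|^2\approx e^{-2\sigma}\mathfrak g$, so that $|Du_0|\leq Cr^{z-1}\leq Cr$.

If $\alpha>0$, let $a=\alpha\log H$ and $b=\tau z$. Since $da=\alpha(1-1/\tau)d\tau$ and $\tau\geq2$,
\begin{equation}\label{ab}
da\wedge db=\alpha(\tau-1)\,d\tau\wedge dz,\qquad da^2+db^2\approx d\tau^2+\tau^2dz^2.
\end{equation}
We have
\[
d\sigma=\sigma(da+db),\qquad m^{2-n}d\zeta=\sigma\big(da+(n-1)db\big),\qquad d\mu=db/\log2.
\]
Thus $\det Dv>0$ and $d\sigma^2+m^{4-2n}d\zeta^2\approx\sigma^2(da^2+db^2)$. As $\sigma\geq H^\alpha$, the second condition in \eqref{hyp} holds when $r_0$ is small. Lemma \ref{reduction} gives $|du_0|^2\approx e^{-2\sigma}m^2\mathfrak g$. Hence $|Du_0|\leq C\sigma e^{-\sigma}/r$, which is bounded and tends uniformly to $0$ with $r$.

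In both cases $u_0$ is continuous on the axis and $\O$ is convex, so $u_0$ is Lipschitz. The bound on $\K(u_0)$ is \eqref{good}.
\end{proof}

From now on $\sigma,\zeta,m,\mu$ are the functions in \eqref{base}, and $S$ is a large integer multiple of $4$. Since $\sigma$ increases to $\infty$ with $\tau$, the set where $|u_0|\leq e^{-S}$ is a tube
\[
T_S=\{r\leq\rho(z),\ z\in I\}.
\]
Here $\rho=\rho_S$ is smooth and $\sup_I\rho\to0$ as $S\to\infty$. We call $\{r=\rho(z)\}$ the \emph{wall} of $T_S$, and we denote by $\zeta_S(z)$, $m_S(z)$, $\mu_S(z)$, $H_S(z)$ the values of $\zeta,m,\mu,H$ on it. If $\alpha=0$ then $\zeta_S=\log\rho$. If $\alpha>0$ then
\begin{equation}\label{wall1}
m_S=SH_S^{-\alpha},\qquad\zeta_S=Sm_S^{n-2}.
\end{equation}
Differentiating $\sigma=S$ along the wall gives $\rho'/\rho=\p_z\sigma/\p_\tau\sigma\approx\log(1/\rho)$. In both cases it follows that, for $S$ large,
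\begin{equation}\label{wall2}
0<\rho'\leq1,\qquad\rho\,\zeta_S'\approx H_S^{\alpha-1}m_S^{n-1}.
\end{equation}
Finally we define $r_S$ by $r_S=e^{-S/2}$ if $\alpha=0$, and by $H(r_S)^\alpha=S$ if $\alpha>0$. We have $\sigma>S$ on $\{r=r_S\}$, so $r_S<\rho(z)$ for all $z\in I$. Moreover
\begin{equation}\label{small}
e^{-S}S/r_S\to0\qquad\text{as }S\to\infty.
\end{equation}

Next we refill the tube without taking the value $0$.

\begin{proposition}\label{refill}
For $S$ large there is a locally Lipschitz map $g_S:T_S\to\overline{B^n}\setminus\{0\}$, equal to $e^Su_0$ on the wall, such that a.e.
\[
\det Dg_S>0,\qquad\K(g_S)\leq CH^{n-1},\qquad|Dg_S|\leq CS/r_S.
\]
\end{proposition}

\begin{proof}
We first define $g_S$ for $r_S\leq r\leq\rho(z)$. If $\alpha=0$ we take $g_S=e^Su_0$. If $\alpha>0$ we use \eqref{ansatz} with the functions
\[
\tilde m=SH^{-\alpha},\qquad\tilde\sigma=S\log(\sigma/S),\qquad\tilde\zeta=S\tilde m^{n-2}.
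\]
In this region $\tilde m\geq1$ and $\tilde\sigma\geq0$. By \eqref{wall1}, $g_S=e^Su_0$ on the wall. With $a,b$ as in \eqref{ab},
\[
d\tilde\sigma=S(da+db),\qquad\tilde m^{2-n}d\tilde\zeta=-(n-2)S\,da,\qquad d\tilde\mu=-da/\log2.
\]
The exterior product of the first two forms is $(n-2)S^2\,da\wedge db$, and the sum of their squares is comparable to $S^2(da^2+db^2)$. Thus \eqref{hyp} holds for $S$ large, and $|dg_S|^2\approx e^{-2\tilde\sigma}\tilde m^2\mathfrak g$. In both cases the required bounds in this region follow from \eqref{good}.

On $\{r=r_S\}$ the index of $Z$ is $0$ and its last argument is $-S/2$ or $S$, which is an even integer. Hence $g_S=e^{-\ell(z)}Z(\theta,0)$ there, where
\[
\ell(z)=z\log(1/r_S)-S\ \text{ if }\alpha=0,\qquad\ell(z)=Sz\log(1/r_S)\ \text{ if }\alpha>0.
\]
In both cases $\ell>0$ on $I$ and $r_S\ell'=H(r_S)^{\alpha-1}$. For $r\leq r_S$ we set
\[
g_S(x',z)=e^{-\ell(z)}Y(x'/r_S).
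\]
By Lemma \ref{blocks} i) this is a continuous, non-vanishing extension with positive Jacobian. Its singular values are comparable to $e^{-\ell}/r_S$ times $1,\dots,1,H(r_S)^{\alpha-1}$. Therefore $|Dg_S|\leq C/r_S$ and
\[
K_O\leq CH(r_S)^{1-\alpha},\qquad K_I\leq CH(r_S)^{(n-1)(1-\alpha)}.
\]
These exponents do not exceed those in \eqref{alpha}, and $H(r_S)\leq H(r)$. So $\K(g_S)\leq CH^{n-1}$ here as well.
\end{proof}

We now place a copy of $g_S$ beside the axis. This removes one point from the image and keeps a rescaled copy of $u_0$ in the thinner tube
\[
T_S'=\{r\leq\rho(z)/16,\ z\in I\}.
\]

\begin{proposition}\label{surgery}
For $S$ large there exist $c_S\in(0,1)$, $y_S\in\R^n$ and a Lipschitz map $u_S:\O\to\R^n$ with $\det Du_S>0$ a.e.\ such that
\begin{itemize}
\item[i)] $u_S=u_0$ outside $T_S$, and $|u_S|\leq e^{-S}$ in $T_S$;
\item[ii)] $u_S(x',z)=c_Su_0(16x',z)$ in $T_S'$, and $|u_S|\geq c_Se^{-S}$ outside $T_S'$;
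\item[iii)] $y_S\notin u_S(\O)$, and $c_Se^{-S}<|y_S|<e^{-S}$;
\item[iv)] $\displaystyle\|Du_S\|_{L^\infty(T_S)}+\int_{T_S}\K(u_S)\to0$ as $S\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
In $T_S$ we use the coordinates $(w,z)\in\overline{B^{n-1}}\times I$, where $w=x'/\rho(z)$. By \eqref{wall2} the Euclidean metric is comparable to $\rho^2|dw|^2+dz^2$. Distortions and norms of derivatives always refer to the Euclidean metric.

\emph{Step 1: three connecting maps.} Let $\Delta=1+3\e_0^{-1}\sup_I\mu_S$ and $t=\log_2(1/|w|)$. We set
\begin{align*}
A_0(w,z)&=G(w,\zeta_S(z))&&\text{for }\tfrac14\leq|w|\leq1,\\
A_1(w,z)&=|w|^\Delta Z_{t\mu_S(z)}(\theta,\zeta_S(z))&&\text{for }\tfrac12\leq|w|\leq1,\\
A_2(w,z)&=|w|^\Delta Z_{(1-t)\mu_S(z)}(\theta,\zeta_S(z))&&\text{for }\tfrac12\leq|w|\leq1.
\end{align*}
When $\alpha=0$ the three formulas coincide. We claim that a.e.
\begin{equation}\label{A}
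\det DA_i>0,\qquad\K(A_i)\leq CH^{n-1},\qquad|DA_i|\leq CS/r_S.
\end{equation}

Each $A_i$ has the form \eqref{ansatz}, with functions $\hat\sigma,\hat\zeta,\hat\mu$ such that $\hat\zeta=\zeta_S(z)$, $0\leq\hat\mu\leq\mu_S$, and $\hat\sigma$ is a positive multiple of $\tau+\log\rho(z)$. The planar determinant is positive because $\zeta_S'>0$. The second condition in \eqref{hyp} is trivial if $i=0$ or $\alpha=0$. Otherwise \eqref{wall1} and $\hat m\leq m_S$ give
\[
|d\hat\mu|\leq\mu_S|dt|+|d\mu_S|\leq\frac{\mu_S}{\Delta\log2}|d\hat\sigma|+\frac CS\,\hat m^{2-n}|d\hat\zeta|,
\]
and both coefficients are at most $\e_0/2$ for $S$ large. So Lemma \ref{reduction} applies. Together with \eqref{wall2} it yields
\[
C^{-1}\mathfrak h\leq\frac{\rho^2|dA_i|^2}{|A_i|^2}\leq CQ^2\mathfrak h,\qquad\mathfrak h=\rho^2|dw|^2+H_S^{2\alpha-2}dz^2,\quad Q=\Delta m_S^{n-1}.
\]
By \eqref{sv},
\begin{equation}\label{AK}
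K_O\leq CQ^nH_S^{1-\alpha},\qquad K_I\leq CQ^nH_S^{(n-1)(1-\alpha)},\qquad|DA_i|\leq CQ/\rho.
\end{equation}
We check that $Q^n\leq CH_S^\alpha$. If $\alpha=0$ then $Q=1$. If $\alpha>0$, then on the wall we have $m_S\leq S\leq e^{2\tau}$, so $\Delta\leq C\log S\leq C\tau$. Since $z<\alpha/n^2$,
\[
Q^n\leq C\tau^ne^{n(n-1)\tau z}\leq C\tau^ne^{\alpha\tau(n-1)/n}\leq CH_S^\alpha.
\]
Now \eqref{AK} gives $K_O\leq CH_S$ and $K_I\leq CH_S^{n-1-(n-2)\alpha}$. In $T_S$ we have $H_S\leq H$, $H_S^\alpha\leq S$ and $\rho>r_S$. Hence \eqref{A} follows from \eqref{alpha}.

\emph{Step 2: gluing.} The maps $h_1=e^Su_0$ and $h_2=g_S$ send $T_S$ into $\overline{B^n}$ and equal $Z_{\mu_S}(\theta,\zeta_S)$ for $|w|=1$. For $i=1,2$ let
\[
\tilde h_i(w,z)=\begin{cases}A_1(w,z)&\text{if }\frac12\leq|w|\leq1,\\2^{-\Delta}h_i(2w,z)&\text{if }|w|\leq\frac12.\end{cases}
\]
These maps are continuous, take values in $\overline{B^n}$, and equal $Z(\theta,\zeta_S)$ for $|w|=1$. Moreover $\tilde h_2$ does not vanish. Next let
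\[
h_3(w,z)=\begin{cases}\frac14\tilde h_1(4w,z)&\text{if }|w|\leq\frac14,\\\Phi\big(\tilde h_2(8(w-w_*),z)\big)&\text{if }w\in D_*,\\A_0(w,z)&\text{for the other }w\in\overline{B^{n-1}}.\end{cases}
\]
By \eqref{Phi1}, $h_3$ is continuous. It omits the point $\Phi(0)$. Indeed, in the first region $|h_3|\leq\frac14<|\Phi(0)|$. In the second region $\Phi$ is injective and $\tilde h_2\neq0$. In the third region we have \eqref{Phi2}. Finally let
\[
h_4(w,z)=\begin{cases}A_2(w,z)&\text{if }\frac12\leq|w|\leq1,\\2^{-\Delta}h_3(2w,z)&\text{if }|w|\leq\frac12.\end{cases}
\]
This map is continuous, takes values in $\overline{B^n}$, and equals $e^Su_0$ on the wall. Since $|A_2|\geq2^{-\Delta}$, it omits $2^{-\Delta}\Phi(0)$.

We define $u_S=e^{-S}h_4$ in $T_S$ and $u_S=u_0$ elsewhere, and we set
\[
c_S=4^{-\Delta-1},\qquad y_S=e^{-S}2^{-\Delta}\Phi(0).
\]
Properties i) and iii) hold because $|u_0|>e^{-S}$ outside $T_S$. For $|w|\leq\frac1{16}$ we have $h_4(w,z)=c_Sh_1(16w,z)$. For the other $w$ we have $|h_4|\geq c_S$, since $|A_1|,|A_2|\geq2^{-\Delta}$ and $|A_0|,|\Phi|\geq\frac14$. This is ii).

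\emph{Step 3: estimates.} The map $h_4$ consists of six pieces. Each is obtained from one of $e^Su_0$, $g_S$, $A_0$, $A_1$, $A_2$ by the following operations:
\begin{itemize}
\item[*] a change of variables $(x',z)\mapsto(c(x'-\rho(z)w_0),z)$, with $c>0$ and $w_0$ independent of $S$;
\item[*] multiplications by constants in $(0,1]$ and, possibly, one composition with $\Phi$.
\end{itemize}
Since $|\rho'|\leq1$, the differentials of these changes of variables are bounded together with their inverses. The same is true for $\Phi$, and all these operations preserve orientation. Hence $\det Du_S>0$ a.e., and Propositions \ref{collapse} and \ref{refill} together with \eqref{A} give
\[
\int_{T_S}\K(u_S)\leq C\int_{T_S}H^{n-1},\qquad\|Du_S\|_{L^\infty(T_S)}\leq C\|Du_0\|_{L^\infty(T_S)}+Ce^{-S}S/r_S.
\]
Thus $u_S$ is Lipschitz, and iv) follows from \eqref{Hint}, \eqref{small} and Proposition \ref{collapse}.
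\end{proof}

It remains to repeat this operation at smaller and smaller scales.

\begin{proof}[Proof of Theorem \ref{main}]
We construct Lipschitz maps $u^k$, numbers $S_k\uparrow\infty$ and $a_k\in(0,1]$, and points $y_k$. Writing
\[
U_k=\{(x',z);\ (16^kx',z)\in T_{S_k}\},\qquad\delta_k=a_ke^{-S_k},
\]
we require that
\begin{itemize}
\item[*] $u^k(x',z)=a_ku_0(16^kx',z)$ in $U_k$, and $|u^k|\geq\delta_k$ outside $U_k$;
\item[*] $u^k$ omits $y_1,\dots,y_k$, and $\delta_i<|y_i|<\delta_{i-1}$ for $1\leq i\leq k$.
\end{itemize}
We start with $u^0=u_0$, $a_0=1$ and any large $S_0$. Given $u^k$, we take $S>S_k$ and set
\[
u^{k+1}(x',z)=a_ku_S(16^kx',z)\ \text{ in }U_k,\qquad u^{k+1}=u^k\ \text{ elsewhere}.
\]
We let $S_{k+1}=S$, $a_{k+1}=a_kc_S$ and $y_{k+1}=a_ky_S$. By Proposition \ref{surgery} the first requirement holds at rank $k+1$, and $\delta_{k+1}<|y_{k+1}|<\delta_k$. In $U_k$ we have $|u^{k+1}|\leq\delta_k$, so $y_1,\dots,y_k$ are still omitted. The point $y_{k+1}$ is omitted in $U_k$ by iii), and outside $U_k$ because $|u^{k+1}|\geq\delta_k$ there.

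The map has been changed only where $(16^kx',z)\in T_S$. Since $k$ is fixed, iv) allows us to take $S$ so large that on this set $|Du^{k+1}|\leq1$ and the integral of $\K(u^{k+1})$ is at most $2^{-k}$.

The maps $u^k$ are then uniformly Lipschitz and vanish on the axis. Near any point off the axis the sequence is eventually constant, because $U_k\subset\{r\leq16^{-k}\}$. The limit $u$ is therefore Lipschitz, has positive Jacobian a.e., vanishes on the axis, and omits every $y_k$. By Fatou's lemma,
\[
\int_\O\K(u)\leq\int_\O\K(u_0)+\sum_{k\geq0}2^{-k}<\infty.
\]
Since $y_k\to0$, the set $u(\O)$ contains $0$ and is not a neighbourhood of $0$.
\end{proof}

\textbf{Remark}: The segment collapsed by $u$ runs from one end of $\O$ to the other. By the result of \cite{Ra2} quoted in the Introduction, a non-compact component of a fibre cannot be avoided.

\section{Openness and discreteness when $1/p+1/q<n/(n-1)$}

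In this section $u$, $p$ and $q$ are as in Theorem \ref{positive}. We rely on the following topological result.

\begin{theorem}[Titus--Young \cite{TY}]\label{TY}
Let $u:\O\to\R^n$ be continuous, with totally disconnected fibres. Assume that $\deg(u,U,y)>0$ for every domain $U\Subset\O$ and every $y\in u(U)\setminus u(\p U)$. Then $u$ is open and discrete.
\end{theorem}

The main task is to show that the fibres are totally disconnected. After a translation it is enough to study $F=u^{-1}(0)$. If $p=1$ then $q>n-1$, and $K_I\leq K_O^{n-1}$ belongs to $L^{q/(n-1)}_{\rm loc}$. So we may assume that $p>1$.

Let $x_0\in F$, and write $B_t=B(x_0,t)$ and $S_t=\p B_t$. We fix $R\leq1$ such that $B_R\Subset\O$ and $|u|\leq1/e$ in $B_R$. In $B_R$ we set
\[
\sigma=\log\frac1{|u|}\in[1,\infty],\qquad j=\frac{\det Du}{|u|^n}\quad\text{outside }F.
\]
Almost everywhere in $B_R\setminus F$ we have
\begin{equation}\label{pointwise}
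|\nabla\sigma|^n\leq K_O\,j,\qquad\frac{|\cof Du|}{|u|^{n-1}}\leq K_I^{1/n}j^{(n-1)/n}.
\end{equation}
We also let $\gamma_*=n-\frac n{n-1}$. The first lemma is a Caccioppoli inequality of the type used in \cite{MV,OZ}.

\begin{lemma}\label{cacc}
Let $0\leq\gamma\leq\gamma_*$ and $L>1$, and let $\eta\geq0$ be Lipschitz with compact support in $B_R$. Then
\[
\int_{\{\sigma<L\}}\eta^n\sigma^{\gamma-n}j\leq C(n)\int_{\{\sigma<L\}}K_I\,\sigma^\gamma|\nabla\eta|^n.
\]
\end{lemma}

\begin{proof}
Let $\beta=n-1-\gamma\geq\frac1{n-1}$. Let $\chi:\R\to[0,1]$ be continuous and zero on $[L,\infty)$. We set
\[
\psi(t)=\int_t^\infty\beta s^{-\beta-1}\chi(s)\,ds,\qquad g(y)=\psi\Big(\log\frac1{|y|}\Big)\frac y{|y|^n}.
\]
The field $g$ is $C^1$ in $B^n$ and vanishes near $0$, and $(\dive g)(u)\det Du=\beta\sigma^{\gamma-n}\chi(\sigma)j$. We use \eqref{div} with $\varphi=\eta^n$, and let $\chi$ increase to the indicator function of $(-\infty,L)$. Since $\psi(t)\leq t^{-\beta}$, \eqref{pointwise} gives
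\begin{align*}
\beta\int_{\{\sigma<L\}}\eta^n\sigma^{\gamma-n}j&\leq n\int_{\{\sigma<L\}}\eta^{n-1}|\nabla\eta|\,\sigma^{-\beta}K_I^{1/n}j^{(n-1)/n}\\
&=n\int_{\{\sigma<L\}}\big(\eta^n\sigma^{\gamma-n}j\big)^{\frac{n-1}n}\big(K_I\sigma^\gamma|\nabla\eta|^n\big)^{\frac1n}.
\end{align*}
The left-hand side is finite, so H\"older's inequality gives the result.
\end{proof}

The condition on $p$ and $q$ is used only in the next proposition.

\begin{proposition}\label{gain}
If $x_0$ is not an interior point of $F$, there is $r_1\in(0,R)$ such that
\[
\int_{B_{r_1}\setminus F}\sigma^{-\frac n{n-1}}j<\infty.
\]
\end{proposition}

\begin{proof}
The set $B_R\setminus F$ contains a closed ball. Hence there are $0<r_1<r_2<R$, $c>0$ and $L_0\geq1$ such that
\begin{equation}\label{cap}
\mathcal H^{n-1}(S_t\cap\{\sigma\leq L_0\})\geq c\qquad\text{for }r_1\leq t\leq r_2.
\end{equation}
Let $s=nq/(q+1)\in(1,n)$ and $p'=p/(p-1)$. The assumption on $p$ and $q$ is equivalent to $\frac1s-\frac1{n-1}<\frac1{np'}$. So there is $\kappa>1$ such that $W^{1,s}(\Sp^{n-1})$ embeds in $L^{\kappa np'}(\Sp^{n-1})$. For $L>1$ let
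\[
E(\gamma,t)=\int_{B_t\cap\{\sigma<L\}}\sigma^{\gamma-n}j.
\]
We claim that, for $0<\gamma\leq\gamma_*/\kappa$ and $r_1\leq r<r+\delta\leq r_2$,
\begin{equation}\label{step}
E(\kappa\gamma,r)\leq C\delta^{-n-2\kappa}\big(1+\gamma^nE(\gamma,r+\delta)\big)^\kappa.
\end{equation}
Here and below $C$ does not depend on $L$, $\gamma$, $r$ or $\delta$.

Let $f=\min(\sigma,L)^{\gamma/n}$, a continuous function in $W^{1,n}(B_R)$. Let $e=\sigma^{\gamma-n}j$ on $\{\sigma<L\}$ and $e=0$ elsewhere. By \eqref{pointwise}, $|\nabla f|^n\leq\gamma^nK_O\,e$. For a.e.\ $t\in(r,r+\delta)$ we have $f\in W^{1,n}(S_t)$, and by \eqref{cap} $f\leq L_0$ on a subset of $S_t$ of measure at least $c$. The Sobolev--Poincar\'e inequality on $S_t$ and H\"older's inequality give
\[
\|f\|^n_{L^{\kappa np'}(S_t)}\leq C\big(1+\|\nabla f\|^n_{L^s(S_t)}\big)\leq C\Big(1+\gamma^n\|K_O\|_{L^q(S_t)}\int_{S_t}e\Big).
\]
By Chebyshev's inequality there is a set $T\subset(r,r+\delta)$ of such radii, with $|T|\geq\delta/2$, on which
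\[
\int_{S_t}(K_I^p+K_O^q)\leq\frac C\delta,\qquad\int_{S_t}e\leq\frac4\delta E(\gamma,r+\delta).
\]
Since $p,q\geq1$ and $\delta\leq1$, for $t\in T$ we obtain
\[
\int_{S_t}K_If^{\kappa n}\leq\|K_I\|_{L^p(S_t)}\|f\|^{\kappa n}_{L^{\kappa np'}(S_t)}\leq C\delta^{-1-2\kappa}\big(1+\gamma^nE(\gamma,r+\delta)\big)^\kappa.
\]
We apply Lemma \ref{cacc} with the exponent $\kappa\gamma$ and with
\[
\eta(x)=\frac{|T\cap(|x-x_0|,\infty)|}{|T|}.
\]
This function equals $1$ on $B_r$. Its gradient is bounded by $2/\delta$ and vanishes a.e.\ outside the spheres $S_t$, $t\in T$. This proves \eqref{step}.

For $k\geq0$ let
\[
\gamma_k=\gamma_*\kappa^{-k},\qquad t_k=r_2-\frac{r_2-r_1}{k+1},\qquad X_k=\gamma_k^nE(\gamma_k,t_k).
\]
By \eqref{step},
\[
X_k\leq b_k(1+X_{k+1})^\kappa,\qquad b_k=C\kappa^{-nk}(k+2)^{2n+4\kappa}.
\]
There is $k_0$, independent of $L$, such that $b_k\leq2^{-\kappa}$ for $k\geq k_0$. For these $k$, $X_{k+1}\leq1$ implies $X_k\leq1$. For fixed $L$ we have
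\[
X_k\leq\gamma_k^n\int_{B_R\cap\{\sigma<L\}}j\to0\qquad\text{as }k\to\infty.
\]
By downward induction $X_{k_0}\leq1$, and $k_0$ further steps bound $X_0$ independently of $L$. Since $t_0=r_1$ and $\gamma_*-n=-\frac n{n-1}$, the result follows by letting $L\to\infty$.
\end{proof}

We now prove a lower bound, by pushing a cut-off function forward. This technique is classical for quasiregular maps \cite{Ri2}; compare also \cite{Ra2}.

\begin{lemma}\label{lower}
Let $\eta\geq0$ be Lipschitz with compact support in $B_R$, and equal to $1$ on a connected open set $U$. If $U$ contains a point of $F$ and a point where $\sigma\leq L$, then
\[
L\leq C(n)\int_{\{L<\sigma<2L\}}\big(\eta^nj+K_I|\nabla\eta|^n\big).
\]
\end{lemma}

\begin{proof}
With sums taken over $\O_+\cap u^{-1}(y)$, we define
\[
N(y)=\sum\eta^n,\qquad P(y)=\sum\frac{K_I|\n\nabla\eta|^n}{\det Du}.
\]
Both functions are integrable by \eqref{area}. Since $\cof Du=0$ a.e.\ where $\det Du=0$, \eqref{div} and \eqref{area} show that $N\in W^{1,1}(\R^n)$, with
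\[
\nabla N=\sum\frac{(\cof Du)\nabla(\eta^n)}{\det Du}.
\]
As $|\cof Du|/\det Du=(K_I/\det Du)^{1/n}$, H\"older's inequality for sums gives $|\nabla N|\leq nN^{(n-1)/n}P^{1/n}$. Applying the chain rule to $(N+\e)^{1/n}$ and letting $\e\to0$, we find that $N^{1/n}\in W^{1,n}(\R^n)$ and $|\nabla N^{1/n}|^n\leq P$. By Morrey's inequality in dimension $n-1$, for a.e.\ $\varrho>0$,
\begin{equation}\label{morrey}
\operatorname*{ess\,sup}_{|y|=\varrho}N\leq C(n)\,\varrho\int_{\{|y|=\varrho\}}\Big(\frac N{|y|^n}+P\Big).
\end{equation}

We claim that the left-hand side is at least $1$ for a.e.\ $\varrho\in(e^{-2L},e^{-L})$. Let $\Lambda$ be a Borel set of radii in this interval for which it is less than $1$. Almost every $y$ with $|y|\in\Lambda$ then has no preimage in $U\cap\O_+$. By \eqref{area}, $\det Du=0$, and hence $Du=0$, a.e.\ on $U\cap\{|u|\in\Lambda\}$. Let $\phi(t)=|\Lambda\cap(0,t)|$. The continuous Sobolev function $\phi(|u|)$ has zero gradient a.e.\ in $U$, so it is constant there. But it takes the values $0$ and $|\Lambda|$ in $U$. Thus $|\Lambda|=0$, which is the claim.

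We now divide \eqref{morrey} by $\varrho$, integrate over $(e^{-2L},e^{-L})$, and use \eqref{area}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Assume that $F$ has a connected component $F_0$ with more than one point. This component is closed in $\O$, and $F_0\neq\O$ because $u$ is not constant. So we can choose $x_0\in\O\cap\p F_0$. This point is not interior to $F$, and Proposition \ref{gain} applies. Thus there is $r_1\in(0,R)$ such that $\sigma^{-n/(n-1)}j$ is integrable on $B_{r_1}\setminus F$. Since $F_0$ is connected, we may also assume that $S_t$ meets $F$ for every $t<r_1$.

The set $B_{r_1}\setminus F$ contains a closed ball. Hence there are $0<t_1<t_2<r_1$ and $L_1\geq1$ such that each $S_t$, $t_1\leq t\leq t_2$, contains a point where $\sigma\leq L_1$.

Let $k$ be an integer with $L:=k^{n-1}\geq L_1$. We divide $B_{t_2}\setminus B_{t_1}$ into $k$ concentric shells of equal thickness. For each shell we take a radial function $0\leq\eta_i\leq1$, supported in it, equal to $1$ on a smaller open shell, and with $|\nabla\eta_i|\leq Ck$. Lemma \ref{lower} applies to each $\eta_i$, and the sum of the $k$ inequalities is
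\[
kL\leq C\int_{B_{r_1}\cap\{L<\sigma<2L\}}(j+k^nK_I).
\]
Since $kL=k^n=L^{n/(n-1)}$, we obtain
\[
1\leq C\int_{B_{r_1}\cap\{L<\sigma<2L\}}\big(\sigma^{-\frac n{n-1}}j+K_I\big).
\]
By dominated convergence the right-hand side tends to $0$ as $k\to\infty$. This contradiction shows that all the fibres of $u$ are totally disconnected.

Now let $U\Subset\O$ be a domain and $y=u(x)\notin u(\p U)$, with $x\in U$. We use \eqref{deg} with a function $\phi\geq0$ which is positive at $y$ and supported in a small ball around $y$. It shows that $\deg(u,U,y)\geq0$. If this degree were zero, then $\det Du$, and hence $Du$, would vanish a.e.\ near $x$. The map $u$ would be constant near $x$, which we have excluded. Thus the degree is positive, and Theorem \ref{TY} applies.
\end{proof}

\textbf{Remark}: Exponents below $1$ in Problem 2 reduce to the cases above. If $p<1$, then openness and discreteness hold for $q>n-1$, because $K_I\leq K_O^{n-1}$. They fail for $q\leq n-1$, by Theorem \ref{main} with the pair $(1,n-1)$. In the same way, if $q<1$ they hold exactly when $p>n-1$.

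\section*{Appendix}

Here we construct the branched coverings and prove Lemmas \ref{reduction} and \ref{blocks}. For $y\in\R^{k+1}$, let $\bar y$ be the point obtained by changing the sign of the last coordinate. Let $\Sp^k_+$ and $B^{k+1}_+$ be the closed upper hemisphere and the closed upper half-ball.

For $k\geq1$, we stretch the cube $[0,1]^k$ radially from its centre onto a ball, and then apply the inverse stereographic projection. This gives a bi-Lipschitz homeomorphism $\pi_k:[0,1]^k\to\Sp^k_+$ which commutes with the permutations of the first $k$ coordinates. As in \cite{Zo} we extend it to $\R^k$, by requiring that each reflection in a hyperplane $\{\xi_i=l\}$, $l\in\mathbb Z$, correspond to $y\mapsto\bar y$. The extension is Lipschitz, satisfies $|d\pi_k|^2\approx|d\xi|^2$, has a Jacobian of constant sign, and still commutes with permutations. Its fibres are the orbits of the group of maps
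\[
\xi\mapsto(\epsilon_i\xi_i+2l_i)_{1\leq i\leq k},\qquad l_i\in\mathbb Z,\quad\epsilon_i=\pm1,\quad\epsilon_1\cdots\epsilon_k=1.
\]
We can therefore define $Z:\Sp^{n-2}\times\R\to\Sp^{n-1}$ by
\[
Z(\pi_{n-2}(\xi),\zeta)=\pi_{n-1}(\xi,\zeta).
\]
The map $Z$ is $2$-periodic in $\zeta$, it is bi-Lipschitz from $\Sp^{n-2}_+\times[0,1]$ onto $\Sp^{n-1}_+$, and
\begin{equation}\label{sym}\tag{A.1}
Z(\bar\theta,\zeta)=Z(\theta,-\zeta)=\overline{Z(\theta,\zeta)},\qquad Z(\theta,\zeta)=Z(\theta',\zeta')\ \Rightarrow\ \theta'\in\{\theta,\bar\theta\}.
\end{equation}
The Jacobian of $G$ has constant sign. We orient the target so that it is positive.

\begin{proof}[Proof of Lemma \ref{reduction}]
For $1\leq i\leq n-1$ define $L_i:\Sp^{n-1}\to\Sp^{n-1}$ by
\[
L_i(\pi_{n-1}(\xi))=\pi_{n-1}(\xi_1,\dots,2\xi_i,\dots,\xi_{n-1}).
\]
This is consistent with the description of the fibres. The map $L_i$ is Lipschitz, preserves orientation, commutes with $y\mapsto\bar y$, and has singular values comparable to $1$.

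For $i\leq n-2$, let $R_i\in SO(n)$ exchange the coordinates $i$ and $n-1$ and change the sign of the last coordinate. Then $L_i=R_iL_{n-1}R_i^{-1}$. We write $R_i=e^{W_i}$ with $W_i$ skew-symmetric, and for $t\in\R$ we set
\[
\Lambda_t=\big(e^{tW_1}L_{n-1}e^{-tW_1}\big)\circ\dots\circ\big(e^{tW_{n-2}}L_{n-1}e^{-tW_{n-2}}\big).
\]
Thus $\Lambda_0=L_{n-1}^{\,n-2}$ and $\Lambda_1=L_1\circ\dots\circ L_{n-2}$. For an integer $k\geq0$, $\mu\in[k,k+1]$ and $\theta=\pi_{n-2}(\xi)$, we define
\begin{equation}\label{Zmu}\tag{A.2}
Z_\mu(\theta,\zeta)=\Lambda_{\mu-k}\Big(\pi_{n-1}\big(2^k\xi,\ 2^{-(n-2)(k+1)}\zeta\big)\Big).
\end{equation}
This does not depend on the choice of $\xi$. When $\mu$ is an integer, each of the available formulas gives $\pi_{n-1}(2^\mu\xi,2^{-(n-2)\mu}\zeta)$. Hence $Z_0=Z$, and $Z_\mu(\theta,\zeta)$ is locally Lipschitz in $(\mu,\theta,\zeta)$.

Now let $\sigma,\zeta,\mu$ satisfy \eqref{hyp}, and fix $k$. On the open set $O_k=\{k-1<\mu<k+2\}$ we use the Riemannian metric
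\[
d\sigma^2+m^{4-2n}d\zeta^2+m^2d\theta^2,
\]
for which $|d\mu|\leq\e_0$. We call a locally Lipschitz map $\omega:O_k\to\Sp^{n-1}$ \emph{$M$-regular} if, almost everywhere, $e^{-\sigma}\omega$ has positive Jacobian and the differential of $(\sigma,\omega):O_k\to\R\times\Sp^{n-1}$ has its singular values in $[1/M,M]$. There is a constant $C=C(n)$ such that the following three statements hold.
\begin{itemize}
\item[*] The map $\pi_{n-1}(2^k\xi,2^{-(n-2)(k+1)}\zeta)$ is $C$-regular, because $m\approx2^k$ and $\det Dv>0$.
\item[*] If $\omega$ is $M$-regular, then $L_{n-1}\circ\omega$ is $CM$-regular, by the chain rule.
\item[*] If $\omega$ is $M$-regular, $W$ is skew-symmetric and $2M|W|\e_0\leq1$, then $e^{(\mu-k)W}\omega$ is $2M$-regular. Indeed its differential is $e^{(\mu-k)W}(d\omega+W\omega\,d\mu)$, and the term $W\omega\,d\mu$ has norm at most $1/(2M)$.
\end{itemize}
The right-hand side of \eqref{Zmu} is obtained from the first map by $3(n-2)$ operations of the other two kinds. If $\e_0=\e_0(n)$ is small, it is therefore $M$-regular on $O_k$, with $M=M(n)$. It coincides with $Z_\mu(\theta,\zeta)$ on $\{k\leq\mu\leq k+1\}$, so the two differentials coincide a.e.\ on that set. Since $(\sigma,\omega)\mapsto e^{-\sigma}\omega$ is conformal with factor $e^{-\sigma}$, we obtain \eqref{form} and the sign of the Jacobian.
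\end{proof}

\begin{proof}[Proof of Lemma \ref{blocks}]
For each $k\geq1$ there is a bi-Lipschitz homeomorphism
\[
\Theta_k:B^{k+1}_+\to[0,1]^{k+1}\qquad\text{with}\qquad\Theta_k(\pi_k(\xi))=(\xi,0)\ \text{ for }\xi\in[0,1]^k.
\]
Indeed, the conical extension of these boundary values sends the half-ball onto the pyramid with base $[0,1]^k\times\{0\}$ and apex $(\frac12,\dots,\frac12,1)$. The radial stretching from an interior point then sends this pyramid onto the cube and fixes its base.

i) Let $Y=\pi_{n-1}\circ\Theta_{n-2}$ on $B^{n-1}_+$. The boundary of the half-ball is sent to the equator of $\Sp^{n-1}$, so we can extend $Y$ by $Y(\bar w)=\overline{Y(w)}$. The extension is Lipschitz, satisfies $|dY|^2\approx|dw|^2$, has a Jacobian of constant sign, and equals $Z(\theta,0)$ on $\Sp^{n-2}$. These boundary values lie in the equator. So if the sign is the wrong one, we can replace $Y(w)$ by $\overline{Y(w)}$.

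ii) For $y\in B^n_+$ write $\Theta_{n-1}(y)=(\xi,\zeta,t)$ with $\xi\in[0,1]^{n-2}$, and set
\[
\Psi(y)=\big(\Theta_{n-2}^{-1}(\xi,t),\ \zeta\big).
\]
Then $\Psi:B^n_+\to B^{n-1}_+\times[0,1]$ is a bi-Lipschitz homeomorphism, and $\Psi(Z(\theta,\zeta))=(\theta,\zeta)$ on $\Sp^{n-2}_+\times[0,1]$. It therefore sends the flat face $\{y_n=0\}$ onto the part of $B^{n-1}_+\times[0,1]$ lying in
\[
\Sigma=\{w_{n-1}=0\}\cup\{\zeta=0\}\cup\{\zeta=1\}.
\]
The map $G$ is a locally bi-Lipschitz homeomorphism from $\{w_{n-1}\geq0,\ w\neq0\}\times[0,1]$ onto $\{y_n\geq0,\ y\neq0\}$. It sends exactly the points of $\Sigma$ to $\{y_n=0\}$. On $B^n_+$ we define
\[
\Phi(y)=G(w_*+w/8,\zeta),\qquad(w,\zeta)=\Psi(y).
\]
Since $\bar w_*=w_*$, this is a bi-Lipschitz embedding into $\{y_n\geq0\}$ which sends exactly the flat face to $\{y_n=0\}$. Its extension by $\Phi(\bar y)=\overline{\Phi(y)}$ is injective and Lipschitz, satisfies $|d\Phi|^2\approx|dy|^2$, and has $\frac38\leq|\Phi|\leq\frac58$. The identity \eqref{Phi1} holds on $\Sp^{n-2}_+\times[0,1]$ by construction, and everywhere by \eqref{sym} and periodicity.

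To determine the orientation, consider the map equal to $\Psi$ on $B^n_+$ and to the above inverse of $G$ on $\{|y|\geq1,\ y_n\geq0\}$. It is a homeomorphism of the half-space $\{y_n\geq0\}$ onto $\{w_{n-1}\geq0\}\times[0,1]$. Hence $\Psi$ has the same orientation as $G^{-1}$, and $\Phi$ preserves orientation.

Finally, $\Psi(0)=(w_0,\zeta_0)$ with $|w_0|<1$, because $0\notin\Sp^{n-1}_+$. If $G(w,\zeta)=\Phi(0)$, then by \eqref{sym} the point $w$ equals $w_*+w_0/8$ or $w_*+\bar w_0/8$. Both points lie in $D_*$, which proves \eqref{Phi2}.
\end{proof}

\end{document}
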